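# The prime number theorem for thin hypotenuses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma<\mathrm{SL}_2(\mathbb Z)$ be finitely generated and without parabolic elements, with critical exponent above an absolute constant $\delta_0<1$. We prove that every $\Gamma$-orbit of Pythagorean triples with no congruence obstruction contains infinitely many prime hypotenuses, and we find their asymptotic number. Previously, only hypotenuses with at most four prime factors were known to occur infinitely often. We also obtain infinitely many primes $a^2+b^2$ for which $a/b$ has bounded partial quotients.

## 1. Introduction

Identify the row vector $z=(z_1,z_2)\in\mathbb Z^2$ with $z_1+iz_2$. It gives the Pythagorean triple $(z_1^2-z_2^2,\,2z_1z_2,\,|z|^2)$. Let $\Gamma<\mathrm{SL}_2(\mathbb Z)$ be finitely generated, without parabolic elements, and of critical exponent $\delta>1/2$. Let $x_0$ be primitive. Kontorovich and Oh [KO] proved that
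$$\#\{z\in x_0\Gamma:|z|^2\le N\}\sim c_{x_0,\Gamma}N^\delta,\qquad c_{x_0,\Gamma}>0.\tag{1}$$
Here $\delta<1$, so the hypotenuses form a thin set of integers. There are such groups with $\delta$ arbitrarily close to $1$ [BK1]. Call the orbit *admissible* if for every $q$ it contains a $z$ with $(|z|^2,q)=1$.

Whether such an orbit has infinitely many prime hypotenuses is a basic test problem for the affine sieve of Bourgain, Gamburd and Sarnak [BGS]. For $\delta$ near $1$, infinitely many hypotenuses were known to have at most $R$ prime factors, with:

* $R=13$, by Kontorovich [Ko] and Kontorovich–Oh [KO];
* $R=7$, by Hong–Kontorovich [HK];
* $R=4$, by Bourgain–Kontorovich [BK3], extended to $\delta>0.984$ by Ehrman [Eh].

Primes are known for *linear* forms on thin orbits, whose values fill sets of positive density [BK1, BK2]; see also the recent preprints [Sh, Zh]. The theorems [FI, Me] on sparse sets of Gaussian primes let one coordinate run freely. Neither feature is available here.

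**Theorem 1.** *There is an absolute constant $\delta_0<1$ such that, if $\delta>\delta_0$ and $x_0\Gamma$ is admissible, then*
$$\#\{z\in x_0\Gamma:\ |z|^2\le N,\ |z|^2\text{ prime}\}\sim c'_{x_0,\Gamma}\frac{N^\delta}{\log N},\qquad c'_{x_0,\Gamma}>0.$$

**Theorem 2.** *Let $A$ be a sufficiently large integer, and let $\delta_A$ be the Hausdorff dimension of the set of reals with all partial quotients at most $A$. The number of primes $a^2+b^2\le N$ with $0<a<b$ such that $a/b$ has a continued fraction with all partial quotients at most $A$ is $\asymp_A N^{\delta_A}/\log N$.*

We have not computed $\delta_0$. The proof gives a value very close to $1$.

Both results follow from one statement. Let $\mathbb M$ be the free monoid generated by $\mathsf U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\mathsf L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. Let $\mathcal P$ be the set of primitive vectors with positive coordinates. By Euclid's algorithm, each $z\in\mathcal P$ equals $(1,1)g$ for a unique word $g\in\mathbb M$. Call $\mathcal O\subset\mathcal P$ **regular** if:

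1. in the words of its elements, runs of equal letters have length at most some constant $A$;
2. the sets $\mathcal O^g=\{x\in\mathcal P:xg\in\mathcal O\}$, for $g\in\mathbb M$, form a finite family $\mathcal F$.

**Theorem 3.** *There is an absolute $c_0>0$ with the following property. For each regular set $\mathcal O$ there is $q_1$ such that, for every fixed multiple $q_0$ of $q_1$,*
$$\sum_{\substack{z\in\mathcal O\\|z|^2\le N}}\Lambda(|z|^2)=(\mathfrak S+o(1))\,\#\{z\in\mathcal O:|z|^2\le N,\ (|z|^2,q_0)=1\}+O_{\mathcal O,q_0}(N^{1-c_0}),$$
*where $\mathfrak S=\frac{q_0}{\varphi(q_0)}\prod_{p\nmid q_0}\frac{1-\chi_4(p)/p}{1-p^{-2}}>0$.*

**Method.** As in [BK1–BK3], we write $z=xg$ with independent variables and measure all errors against the number of all lattice points. Type I and Type II sums then become sums of a function $a(x)$ over special sublattices of $\mathbb Z^2$.

A second moment over all sublattices stops at the exponents $1/2$ and $1/3$, the barriers familiar from Duke, Friedlander and Iwaniec [DFI]. For so sparse a sequence, the ranges left over cannot be discarded trivially. We cross both barriers with a *fourth* moment (§7), which is controlled by the Gowers $U^3$ norm of $a$.

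The other main step (§6) shows that regular sets are $U^3$-close to smooth functions, with a power saving whose exponent is absolute. Compare [BKM] for automatic sequences defined by digits. We use no expansion theorem for thin groups.

## 2. Theorem 3 implies Theorems 1 and 2

*Proof of Theorem 1.* We check that $\mathcal O=x_0\Gamma\cap\mathcal P$ is regular. In the tree dual to the Farey tessellation, let $e$ be the edge crossing the geodesic from $(1,0)$ to $(0,1)$. Take a finite subtree containing $e$, its translates by generators of $\Gamma$, and a triangle with vertex $x_0$. The union of its $\Gamma$-translates is a subtree $\mathcal C$ with finitely many $\Gamma$-orbits of edges.

Suppose $z=xg\in\mathcal O$ with $x\in\mathcal P$ and $g\in\mathbb M$. Any subtree containing $e$ and a triangle with vertex $z$ contains $eg$. Hence $eg\in\mathcal C$. Edge stabilizers are finite, so these $g$ lie in finitely many cosets $g\Gamma$. As $\mathcal O^g$ depends only on $g\Gamma$, condition 2 holds. A long run would give two suffixes $g$ and $\mathsf U^jg$ (or $\mathsf L^jg$) in one coset, and so a parabolic element of $\Gamma$. Thus condition 1 holds.

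The other quadrants are treated by conjugating $\Gamma$ by the rotation $i$. The set $\{z\in x_0\Gamma:(|z|^2,q_0)=1\}$ is a nonempty finite union of orbits of $\{\gamma\in\Gamma:\gamma\equiv I\bmod q_0\}$. Apply (1) to each of them. Theorem 3 and partial summation give the result, with $\delta_0=\max(1-c_0,\frac12)$. ∎

*Proof of Theorem 2.* The coprime pairs $(a,b)$ in question are those whose words end in $\mathsf U$ and have runs of length at most $A$. They form a regular set. By Hensley [He1, He2], it has $\asymp N^{\delta_A}$ elements with $a^2+b^2\le N$, and $\delta_A\to1$.

The words $\mathsf{UL}$ and $\mathsf U^2\mathsf L$ generate $\mathrm{SL}_2(\mathbb Z/q_0)$ as a monoid. So appending a word of bounded length moves any element, within the set, into the class $(0,1)\bmod q_0$. Hence the count on the right of Theorem 3 is $\asymp N^{\delta_A}$. ∎

## 3. Conventions and tools

From now on $\mathcal O$ is regular. **The letters $c,C$ denote absolute positive constants**, which may change from line to line. Implied constants may depend on $\mathcal O$, $q_0$, $\varepsilon$, fixed cutoffs, and the implied constants in hypotheses. All scales are assumed large.

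Frequencies $\xi$ are column vectors, and $\hat f(\xi)=\sum_xf(x)e(x\xi)$, with an integral for functions on $\mathbb R^2$. For reals and frequencies, $\|\cdot\|$ is the distance to the nearest integer point. For matrices it is the Euclidean norm.

A function *lives at scale $X$* if it is $O(1)$ and supported where $x_1,x_2$ are positive and $\asymp\sqrt X$. Such a function on $\mathbb R^2$ is *$Q$-smooth* if its derivatives of order $j$ are $O_j((Q/\sqrt X)^j)$. A *piece at scale $X$* is a function $1_{\mathcal O'}(x)V(|x|^2/X)$ with $\mathcal O'\in\mathcal F$ and a fixed $V\in C_c^\infty(0,\infty)$. It lives at scale $X$.

### Sections

A *$Y$-section* is a set $\mathcal G$ of words with bounded runs and $\|g\|^2\asymp Y$, none of which is a suffix of another.

If $g$ begins with a run of length $j$, its row sums have ratio at most $j+1$. So the rows of $g\in\mathcal G$ have comparable size, and by transposition so do the columns. Since $\det g=1$, all four entries are $\asymp\sqrt Y$. Consequently:

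* the cones $\mathbb R_{>0}^2g$ are disjoint and have angle $\asymp1/Y$, so $\#\mathcal G\ll Y$;
* any one row or column determines $g$ up to $O(1)$ choices;
* $|xg|\asymp|x|\sqrt Y$ on the closed positive quadrant;
* a $Y_1$-section times a $Y_2$-section is a $Y_1Y_2$-section, with unique factorization.

Put $(a*\mathcal G)(z)=\sum_{g\in\mathcal G}a(zg^{-1})$. If $a$ lives at scale $X$, then $a*\mathcal G$ lives at scale $XY$.

Let $\mathcal G(Y)$ consist of the words with runs of length at most $A$ that satisfy $\|g\|^2\ge Y$ while no proper suffix does. Put $\mathcal G_{\mathcal O'}=\{g\in\mathcal G(Y):\mathcal O^g=\mathcal O'\}$. Outside a ball $|z|^2\ll Y$ we have the *cutting identity*
$$1_{\mathcal O}=\sum_{\mathcal O'\in\mathcal F}1_{\mathcal O'}*\mathcal G_{\mathcal O'}.\tag{2}$$
It holds for every member of $\mathcal F$, so it can be iterated. Thus a piece at scale $XY$ is $V(|z|^2/XY)$ times a sum of $O(1)$ terms $a*\mathcal G$, with $a$ a piece at scale $X$.

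### Standard facts

**(T1)** (Vinogradov; [GT2, Lemma 3.2].) Suppose $\|s\alpha-\beta\|\le\epsilon$ for $\gg\eta S$ integers $|s|\ll S$, where $S,\epsilon^{-1}\ge\eta^{-C}$. Then $\|q\alpha\|\ll\eta^{-C}\epsilon/S$ for some $1\le q\ll\eta^{-C}$.

**(T2)** (The large sieve.) If $f$ lives at scale $X$, then $\{\xi\bmod\mathbb Z^2:|\hat f(\xi)|\ge\eta X\}$ is covered by $O(\eta^{-2})$ balls of radius $X^{-1/2}$.

**(T3)** (Lattice point counting with Selberg's bound $\lambda_1\ge3/16$ [Se].) A residue class modulo $d$ contains $O(T/d^3+T^{3/4})$ elements $g\in\mathrm{SL}_2(\mathbb Z)$ with $\|g\|^2\ll T$. This is $O(T/d^3)$ when $T\ge d^{12}$.

**(T4)** (Fourier inversion.) A $Q$-smooth function at scale $X$ equals $\int\omega(\beta)e(x\beta/\sqrt X)\,d\beta$ with $\omega(\beta)\ll Q^3(1+|\beta|)^{-3}$.

**(T5)** (Möbius inversion.) The indicator of the primitive vectors is $\sum_{d\le\Delta,\,d\mid x}\mu(d)+E(x)$, where $\sum|E|\ll X/\Delta$ and $\sum|E|^2\ll X/\sqrt\Delta$ over $0<|x|^2\ll X$. The sum of a $Q$-smooth $W$ over the primitive vectors in a primitive class modulo $q$ is
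$$q^{-2}\prod_{p\nmid q}(1-p^{-2})\int W+O(QX^{3/4}).$$

### The Gowers norm

For $f$ on $\mathbb Z^2$ supported in $|x|^2\ll X$, put $\partial_hf(x)=\overline{f(x)}f(x+h)$ and
$$\|f\|_X^8=X^{-4}\sum_{h,h'}\Big|\sum_x\partial_h\partial_{h'}f(x)\Big|^2.$$
Up to a constant factor this is the $U^3$ norm on $(\mathbb Z/M)^2$, for $M$ a large multiple of $\sqrt X$; see [GT1]. It is a norm, it is unchanged by multiplication by $e(x\xi)$, and
$$X^{-1}\sup|\hat f|\ll\|f\|_X\ll X^{-1/2}\|f\|_2 .$$
Restricting $f$ to a coset of a sublattice does not increase it.

Suppose $f\ll1$ and $1\le H\ll\sqrt X$. Average the inner sum over the shifts $(j,0)$ with $1\le j\le H$, and apply Cauchy–Schwarz and Parseval. This gives
$$\|f\|_X^8\ll\frac1H\sum_{|j|<H}\sup_\xi\big|X^{-1}\widehat{\partial_{(j,0)}f}(\xi)\big|^2.\tag{3}$$
The same proof works on $\mathbb R^2$, with an integral over the shifts.

## 4. Oscillation and congruences

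Let $I$ be an interval inside a fixed bounded set. Suppose $\phi'=p/r$ on $I$, where $p,r$ are real polynomials of degrees at most $2$ and $4$, and $0<r\ll1$. Write $\|p\|$ for the largest absolute value of a coefficient of $p$. Then
$$\int_Ie^{i\phi}\ll\|p\|^{-1/3}.\tag{4}$$
Indeed, $|p|\le\|p\|^{1/3}$ on a set of measure $O(\|p\|^{-1/3})$. The rest splits into $O(1)$ intervals on which the first derivative test applies.

Put $\psi_{k,t}(z)=(z/|z|)^k|z|^{it}$ for $k\in\mathbb Z$ and $t\in\mathbb R$. The next lemma is in the spirit of Kaufman [Ka].

**Lemma 4.** *Let $\mathcal G$ be a $Y$-section, $I\subset(0,\infty)$ a fixed compact interval, and $H=|t|+|k|/Y$. Let $b_g$ be vectors of norm $O(1)$ in a Hilbert space, and let $A_g$ be functions with $A_g,A_g'\ll1$. Then*
$$\int_I\Big\|\sum_{g\in\mathcal G}A_g(\theta)\,\psi_{k,t}((\theta,1)g)\,b_g\Big\|\,d\theta\ll Y(H^{-1/8}+Y^{-1/4}).$$

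*Proof.* View the rows $r_1,r_2$ of $g$ as complex numbers, and write $r_2/r_1=u+iy$. Then $y=|r_1|^{-2}\asymp1/Y$ and $u=g_{21}/g_{11}+O(1/Y)$. So an interval of length $1/Y$ contains $u$ for only $O(1)$ elements $g$.

The phase of $\psi_{k,t}((\theta,1)g)$ has derivative
$$\frac{t(\theta+u)-ky}{(\theta+u)^2+y^2}.$$
Apply Cauchy–Schwarz and expand the square. For a pair $g,g'$, the difference of phases has the form required in (4), with $\|p-p_0\|\ll H/Y^2$, where
$$p_0=(t(\theta+u)-ky)(\theta+u')^2-(t(\theta+u')-ky')(\theta+u)^2.$$
With $\Delta=u'-u$ we have $p_0(-u)=-ky\Delta^2$ and $p_0'(-u)=t\Delta^2-2ky\Delta$. Hence $\|p\|\gg H|\Delta|^3$ when $|\Delta|\ge Y^{-1/2}$. Such a pair contributes
$$\ll\min(1,H^{-1/3}|\Delta|^{-1})\le H^{-1/4}|\Delta|^{-3/4},$$
for a total of $O(Y^2H^{-1/4})$. There are $O(Y^{3/2})$ other pairs. ∎

The next proof combines the multiplicity argument of [SX, Ga] with an operator argument of the kind introduced by Dolgopyat [Do].

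**Proposition 5.** *There is $q_1$ with the following property. Let $q_1\mid q_0\mid q$. Let $f\ll1$ be a function on the primitive vectors modulo $q$, with mean zero on every primitive class modulo $q_0$. Then, for $\mathcal O'\in\mathcal F$ and $W$ $Q$-smooth at scale $X$,*
$$\sum_{x\in\mathcal O'}f(x)W(x)\ll(qQ)^CX^{1-c}.$$

*Proof.* **Reduction.** The group $\mathrm{SL}_2(\mathbb Z)$ acts unitarily on functions on the primitive vectors modulo $q$, by $(gf)(x)=f(xg)$. The *level* of an irreducible constituent $\mathcal H$ is the least $d\mid q$ such that the action factors through $G=\mathrm{SL}_2(\mathbb Z/d)$. If $d\mid q_0$, then $\mathcal H$ consists of functions constant on classes modulo $q_0$, so $f\perp\mathcal H$.

Take $q_1=d_0!$ with $d_0$ large. At a cost $q^C$ we may assume that $f$ lies in one $\mathcal H$, of level $d>d_0$.

We have $\dim\mathcal H\gg d^{1/2}$. For $d=p^n$, the conjugates of $\mathsf U^{p^{n-1}}$ generate the kernel of reduction modulo $p^{n-1}$, so $\mathsf U$ has an eigenvalue of order $p^n$. Conjugation by diagonal matrices then gives at least $\varphi(p^n)/4$ distinct eigenvalues. The general case follows by taking tensor products.

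By Mellin inversion, $W=\frac1{2\pi i}\int X^sh_s\,ds$. Here $h_s$ is entire in $s$ and homogeneous of degree $-2s$, and its $C^1$ norm on the unit circle is $O_B(Q^{B+1}|s|^{-B})$ in vertical strips. Put $c=10^{-4}$. It suffices to continue $\sum_{x\in\mathcal O'}f(x)h_s(x)$ holomorphically to $1-c\le\Re s\le2$, with bound $(q|s|)^C\|h_s\|_{C^1}$. We do so in each rectangle $|\Im s-t_0|\le1$. Set
$$D=\max(d^{1/16},|t_0|),\qquad T=D^{192}.$$

**Transfer operators.** Consider functions $\Phi$ from the positive quadrant to $\mathcal H$, homogeneous of degree $-2s$. Identify them with their restrictions to the unit arc, and use the norm $\|\Phi\|_*=\sup\|\Phi\|+D^{-2}\operatorname{Lip}\Phi$. For $\mathcal G\subset\mathcal G(T)$ put
$$\mathcal L_{\mathcal G}\Phi(x)=\sum_{g\in\mathcal G}g\,\Phi(xg).$$
By (2), the functionals $Z_{\mathcal O'}(\Phi)=\sum_{x\in\mathcal O'}\Phi(x)(x)$ satisfy a system $Z=Z^0+Z\mathbf L$ for $\Re s>1$. Here $Z^0$ consists of sums of $O(T)$ terms, and $\mathbf L$ is an $\mathcal F\times\mathcal F$ matrix of operators $\mathcal L_{\mathcal G}$. We shall prove
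$$\|\mathcal L_{\mathcal G_1}\mathcal L_{\mathcal G_2}\|\ll T^{2c}D^{-1/8}\le D^{-1/16}.\tag{5}$$
For $d_0$ large this gives $\|\mathbf L^2\|\le\frac12$. Then $Z=Z^0(1-\mathbf L)^{-1}$, applied to $\Phi=h_sf$, is the required continuation.

Let $\|\Phi\|_*\le1$. Each $g$ contracts angles by a factor $\asymp1/T$, so
$$\sup\|\mathcal L_{\mathcal G}\Phi\|\ll T^c,\qquad\operatorname{Lip}(\mathcal L_{\mathcal G}\Phi)\ll T^cD.$$
Thus the Lipschitz part of (5) is automatic, and only the supremum needs attention.

*Case $D=d^{1/16}$.* Fix a unit vector $x$. Sort the $g$ into $O(D^3)$ groups, in each of which the direction of $xg$ lies in an arc of length $D^{-3}$. Replacing $\Phi$ by a constant on each arc costs $O(T^c/D)$. By (T3), each group gives an operator
$$\sum_g|xg|^{-2s}g=\sum_{\bar g\in G}m(\bar g)\,\bar g,\qquad m(\bar g)\ll T^c/|G|.$$
By Plancherel on $G$, its norm on $\mathcal H$ is $O(T^c(\dim\mathcal H)^{-1/2})=O(T^cD^{-4})$. Hence $\|\mathcal L_{\mathcal G}\|\ll T^c/D$.

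*Case $D=|t_0|$.* Put $\Psi=\mathcal L_{\mathcal G_2}\Phi$. Replacing $\Phi$ by a constant on the arc of each cone costs $O(T^cD^2/T)$. Lemma 4 with $k=0$ then gives $\int_I\|\Psi(\theta,1)\|\,d\theta\ll T^cD^{-1/8}$. The cones of $\mathcal G_1$ are disjoint, have angle $\asymp1/T$, and have slopes in a fixed compact $I\subset(0,\infty)$. Therefore
$$\sup\|\mathcal L_{\mathcal G_1}\Psi\|\ll T^c\Big(\int_I\|\Psi(\theta,1)\|\,d\theta+T^{-1}\operatorname{Lip}\Psi\Big)\ll T^{2c}D^{-1/8}.\qquad∎$$

Fix a multiple $q_0$ of $q_1$, and split every member of $\mathcal F$ into residue classes modulo $q_0$. The identity (2) and Proposition 5 remain valid for the new family. So we may assume that each nonempty member, including $\mathcal O$, lies in a single primitive class $b$. Put
$$\varpi_b(x)=q_0^2\prod_{p\nmid q_0}(1-p^{-2})^{-1}\cdot1_{\{x\text{ primitive},\ x\equiv b\ (q_0)\}},$$
which has mean $1$. If $\mathcal O'$ in (2) has class $b'$, then $b'g\equiv b$ for all $g\in\mathcal G_{\mathcal O'}$. Hence $(\varpi_{b'}\rho)*\mathcal G_{\mathcal O'}=\varpi_b\cdot(\rho*\mathcal G_{\mathcal O'})$ for any $\rho$. We write simply $\varpi$, the class being clear from the context.

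## 5. Fourier uniformity

Fix a smooth $\phi\ge0$ of integral $1$, supported in the unit disc of $\mathbb C$. Put $\phi_Q(\lambda)=Q^2\phi(Q(\lambda-1))$ and
$$S_Qa(z)=\sum_xa(x)|x|^{-2}\phi_Q(z/x).$$
If $a$ lives at scale $X$ and $Q\le\sqrt X$ is large, then $S_Qa$ is $Q$-smooth at scale $X$.

**Proposition 6.** *If $a$ is a piece at scale $X$, $Q\le X^c$ and $\rho=S_Qa$, then*
$$\sup_\xi|\hat a(\xi)-\widehat{\varpi\rho}(\xi)|\ll XQ^{-c}.$$

*Proof.* We first show that
$$|\hat a(\xi)|\ge\eta X\ \Longrightarrow\ \|q\xi\|\ll\eta^{-C}X^{-1/2}\ \text{ for some }1\le q\ll\eta^{-C}.\tag{6}$$
We may assume $\eta\ge X^{-c}$. Cut with $Y=\sqrt X$, and remove the weight $V(|xg|^2/X)$ by (T4). We obtain a piece $a'$ at scale $\sqrt X$ and a frequency $\beta$ with $\sum_g|\hat a'(g\xi+\beta)|\gg\eta X$.

By (T2), for $\gg\eta^3Y$ elements $g$ the point $g\xi$ lies in one ball of radius $X^{-1/4}$ modulo $\mathbb Z^2$. Look at the first coordinate $g_{11}\xi_1+g_{12}\xi_2$ and fix a popular value of $g_{12}$. Then (T1) gives the assertion for $\xi_1$. The same argument applies to $\xi_2$, proving (6).

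Suppose $\xi$ is not of the form $r/q+\beta$ with $r\in\mathbb Z^2$, $q\le Q^3$ and $|\beta|\le Q^3/\sqrt X$. Then $\hat a(\xi)\ll XQ^{-c}$ by (6). Also $\widehat{\varpi\rho}(\xi)\ll X/Q$, by (T5) with $\Delta=Q$ and Poisson summation.

Suppose $\xi$ is of that form. Let $m$ be the mean of $e(xr/q)$ over the primitive classes modulo $qq_0$ above the class of $a$. Proposition 5 and (T5) give
$$\hat a(\xi)-\widehat{\varpi\rho}(\xi)=m\big(\hat a(\beta)-\hat\rho(\beta)\big)+O(Q^CX^{1-c}).$$
Viewing $\beta$ as a complex number, we have $\hat\rho(\beta)=\int\phi_Q(\lambda)\hat a(\bar\lambda\beta)\,d\lambda$. If $|\beta|\sqrt X\le Q^{1/2}$, this differs from $\hat a(\beta)$ by $O(XQ^{-1/2})$. Otherwise both terms are $O(XQ^{-c})$ by (6). ∎

## 6. Gowers uniformity

**Lemma 7.** *If $a$ lives at scale $X$ and $\mathcal G$ is a $Y$-section, then $\|a*\mathcal G\|_{XY}^8\ll\|a\|_X$.*

*Proof.* Put $u=a*\mathcal G$. Suppressing complex conjugations,
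$$(XY)^4\|u\|_{XY}^8=\sum_g\ \sum_{x,h_1,h_2,h_3}a(x)\prod_{0\ne\omega\in\{0,1\}^3}u((x+\omega\cdot h)g).$$
Replace $x$ by $x+k_1+k_2+k_3$ and $h_i$ by $h_i-k_i$, and average over $|k_i|\le\sqrt X$. For each $g$, only $O(X(XY)^3)$ tuples $(x,h)$ contribute. Each factor $u$, and each cutoff on a $k_i$, is independent of at least one of $k_1,k_2,k_3$. So three applications of Cauchy–Schwarz in $(\mathbb Z/M)^2$, with $M\asymp\sqrt X$, bound the average over $k$ by $O(\|a\|_X)$. ∎

The next lemma is the key step. Multiplication by a section of about the same scale turns Fourier uniformity into $U^3$ uniformity.

**Lemma 8.** *Let $X=EY$ with $2\le E\le X^c$, and let $\mathcal G$ be a $Y$-section. If $a$ lives at scale $X$ and $\sup|\hat a|\ll E^{-C}X$, then $\|a*\mathcal G\|_{XY}^8\ll E^{-1/4}$.*

*Proof.* We may assume that $\eta=1/E$ is small. Put $u=a*\mathcal G$. By (3), it suffices to rule out
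$$|\widehat{\partial_vu}(\xi)|\ge\eta XY\quad\text{with }v=(j,0),\ 0<|j|<E^{1/4}.$$
Suppose this holds. Since $|vg^{-1}|\ll E^{-1/4}\sqrt X$, the shift by $v$ does not move a point of the support of $u$ out of its cone. So, with $W_ga(x)=e(xg\xi)\,a(x+vg^{-1})$,
$$\sum_{g\in\mathcal G}|\langle W_ga,a\rangle|\ge\eta XY.\tag{7}$$
Let $g^{(1)},g^{(2)}$ be the columns of $g$. Note that $vg^{-1}=j(g_{22},-g_{12})$ is a linear function of $g^{(2)}$ alone.

**Step 1: $\xi_1$ is nearly rational.** Put $T=\eta^{-100}$. Factor $g=g_0h$, where $h$ is the shortest suffix with $\|h\|^2\ge T$. There are $O(T)$ possible $h$, and $\|g_0\|^2\asymp Y/T$. For $\gg\eta Y/T$ prefixes $g_0$, the corresponding part of (7) is $\gg\eta XT$. Fix such a $g_0$.

By Cauchy–Schwarz, $\gg\eta^2T^2$ pairs $h\ne h'$ satisfy $|\langle W_{g_0h}a,W_{g_0h'}a\rangle|\gg\eta^2X$. Among them, $\gg\eta^2T$ pairs share the second column of $h-h'$. For these pairs
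$$|\langle W_{g_0h}a,W_{g_0h'}a\rangle|=\big|\widehat{\partial_wa}\big(g_0(h-h')\xi\big)\big|$$
with one fixed $w$. By (T2), for $\gg\eta^6T$ of them the frequency $g_0(h-h')\xi$ lies in one ball of radius $X^{-1/2}$.

These pairs cannot all have the same difference $h-h'=\Delta$. If they did, every $h'$ would lie on the affine hyperplane $\det(h'+\Delta)=\det h'$. Reduce its primitive equation modulo a prime $\ell\asymp T^{1/12}$. It has $O(\ell^2)$ solutions in $\mathrm{SL}_2(\mathbb F_\ell)$. By (T3) there would be only $O(T^{11/12})$ matrices $h'$, whereas $\eta^6T=T^{0.94}$.

Subtracting two distinct differences, we find a nonzero integer column $n$ with
$$|n|\ll\sqrt T,\qquad\|\xi_1g_0n\|\ll X^{-1/2}.$$
One $n$ serves for $\gg\eta^CY$ prefixes $g_0$. Let $n_0$ be its primitive part. Two matrices in $\mathrm{SL}_2(\mathbb Z)$ that send $n_0$ to the same vector $s$ differ by an integer multiple of $sn_0^\perp$, where $n_0^\perp$ is a primitive row orthogonal to $n_0$. So a given $s$ arises from $O(\sqrt Y/|s|)$ prefixes, and any $S$ vectors $s$ arise from $O(\sqrt{YS})$ prefixes.

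Hence $g_0n$ takes $\gg\eta^CY$ values, all of size $O(\sqrt Y)$. Its first coordinate takes $\gg\eta^C\sqrt Y$ values. Now (T1) gives
$$\|q\xi_1\|\ll\eta^{-C}(XY)^{-1/2},\qquad1\le q\ll\eta^{-C}.$$

**Step 2: $\xi_2/j$ is nearly rational.** Partition the support of $a$ into $O(\eta^{-C})$ cells, each a residue class modulo $q$ in a small square. By Step 1, we can arrange that $e(\xi_1xg^{(1)})$ varies by $O(\eta^2)$ on each cell, for every $g$.

Put $y=vg^{-1}$ and $\lambda=-\xi_2/j$. Then $\xi_2xg^{(2)}=\lambda\det(x,y)$, and $y$ determines $g$ up to $O(1)$ choices. Restricting (7) to a suitable cell gives
$$\Big|\sum_{x,y}b_1(x)b_2(y)\,a(x+y)\,e(\lambda\det(x,y))\Big|\gg\eta^CX^2.\tag{8}$$
Here and below, the $b_i$ are $O(1)$ and supported in a ball of radius $O(\sqrt X)$.

We use the symmetry argument of [GT1]. Apply Cauchy–Schwarz in $x$, which doubles $y$ to $y,y'$. Substitute $x=s-y-y'$ and fix $s$. This gives
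$$\Big|\sum_{y,y'}b_3(y)b_4(y')e(2\lambda\det(y,y'))\Big|\gg\eta^CX^2.$$
Fix $y_2$ and $y_1'$, apply Cauchy–Schwarz again, and sum a geometric series. We find that $\|2\lambda n\|\ll\eta^{-C}X^{-1/2}$ for $\gg\eta^C\sqrt X$ integers $|n|\ll\sqrt X$. By (T1), $\|q'\lambda\|\ll\eta^{-C}/X$ for some $1\le q'\ll\eta^{-C}$.

**Step 3.** Partition both $x$ and $y$ into $O(\eta^{-C})$ cells, so that the variation of the phase in (8) on each pair of cells contributes at most half of its lower bound. On some pair of cells,
$$\eta^CX^2\ll\Big|\sum_{x,y}b_5(x)b_6(y)a(x+y)\Big|\ll X\sup|\hat a|,$$
by Parseval. This contradicts the hypothesis if its exponent $C$ is large enough. ∎

**Lemma 9.** *Let $\rho$ be $Q$-smooth at scale $X$, with $Q\le X^c$. Let $\mathcal G$ be a $Y$-section with $Y\le\sqrt X$. Then there is a $Q^C$-smooth $\rho'$ at scale $XY$ such that $\|\varpi\cdot(\rho*\mathcal G-\rho')\|_{XY}\ll1/Q$.*

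*Proof.* Put $Z=\sqrt{XY}$ and $\sigma(r,t)=(\rho*\mathcal G)(Zrt,Zr)$. This function is bounded and supported on $r,t\asymp1$. It satisfies $\partial_r^j\sigma\ll_jQ^j$ and $\partial_t\sigma\ll QY$.

Put $\gamma=Q^{-48}$. Let $\sigma'$ be the convolution of $\sigma$ in $t$ with a smooth probability density of width $\gamma^{33}$, and define $\rho'$ by $\rho'(Zrt,Zr)=\sigma'(r,t)$. It is $Q^C$-smooth.

By Fourier inversion in $r$, the difference $\sigma-\sigma'$ is an integral combination, of total mass $O(Q)$, of functions $e(\lambda r)V(r)B(t)$. Here $V$ is a fixed real cutoff, $B\ll1$ is supported on $t\asymp1$, and
$$\int BF\ll\gamma^{33}\sup|F'|\quad\text{for all }F\in C^1.\tag{9}$$
We claim that $V(r)B(t)$, as a function of $(rt,r)\in\mathbb R^2$, has $U^3$ norm $O(\gamma^{1/8})$. By the continuous form of (3), it suffices to prove $\mathcal I\ll\gamma$ for $\gamma\le|s|\le1$ and all $\xi\in\mathbb R^2$, where
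$$\mathcal I=\iint\overline{B(t)}B(t+s/r)\,e\big(r(\xi_1t+\xi_2)\big)V(r)^2r\,dr\,dt.$$
Substituting $\theta=t+s/r$ gives
$$\mathcal I=\iint\overline{B(t)}B(\theta)\,A(\theta-t)\,e\Big(\frac{\omega(t)}{\theta-t}\Big)d\theta\,dt,\qquad\omega(t)=s(\xi_1t+\xi_2).$$
The amplitude $A(u)$ is supported on $u/s\asymp1$, with $A\ll|s|^{-1}$ and $A'\ll s^{-2}$.

If $|\xi|\le\gamma^{-30}$, the kernel has $\theta$-derivative $O(\gamma^{-32})$, and (9) gives $\mathcal I\ll\gamma$.

If $|\xi|>\gamma^{-30}$, the $t$ with $|\xi_1t+\xi_2|\le\gamma^{-15}$ contribute $O(\gamma^{15})$. For the other $t$ we have $|\omega(t)|\ge\gamma^{-14}$. Apply Cauchy–Schwarz in $\theta$, and then (4) with
$$p(\theta)=\omega(t')(\theta-t)^2-\omega(t)(\theta-t')^2,\qquad\|p\|\gg|p(t)|=|\omega(t)|\,|t-t'|^2.$$
The square of their contribution is $\ll\gamma^{-2}\gamma^{14/3}\iint|t-t'|^{-2/3}\,dt\,dt'\ll\gamma^2$. This proves the claim.

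The factor $e(\lambda r)$ is a linear phase, so $\sigma-\sigma'$ has $U^3$ norm $O(Q\gamma^{1/8})=O(Q^{-5})$. The eighth power of the discrete norm is a Riemann sum for the continuous one, with error $O(QY/Z)=O(QX^{-1/4})$. Thus $\|\rho*\mathcal G-\rho'\|_{XY}\ll Q^{-5}$. Finally, (T5) with $\Delta=Q^4$ inserts $\varpi$ and gives the bound $\Delta Q^{-5}+\Delta^{-1/4}\ll1/Q$. ∎

**Proposition 10.** *Let $a$ be a piece at scale $X$, and let $2\le J\le X^c$. There is a $J^C$-smooth $\rho$ at scale $X$ with $\|a-\varpi\rho\|_X\ll1/J$.*

*Proof.* Put $E=J^{32}$ and $Y=(X/E)^{1/4}$. Cut twice. The outer weight $V$ is harmless by (T4), so it suffices to approximate $a_0*\mathcal G_1*\mathcal G_2$. Here $a_0$ is a piece at scale $EY^2$, and $\mathcal G_1,\mathcal G_2$ are $Y$-sections.

Let $\rho_0=S_Qa_0$ with $Q=E^C$. By Proposition 6, Lemma 8 applies to $a_0-\varpi\rho_0$ and the $Y^2$-section $\mathcal G_1\mathcal G_2$. So replacing $a_0$ by $\varpi\rho_0$ costs $O(1/J)$.

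By Lemmas 9 and 7, replacing $\rho_0*\mathcal G_1$ by a $Q^C$-smooth $\rho_1$ costs $O(Q^{-1/8})$. A second application of Lemma 9 replaces $\rho_1*\mathcal G_2$ by a $Q^C$-smooth function. ∎

## 7. Beyond the exponents 1/2 and 1/3

From now on $m,n$ are Gaussian integers. We also identify $n=n_1+in_2$ with the matrix $\left(\begin{smallmatrix}n_1&n_2\\-n_2&n_1\end{smallmatrix}\right)$, which acts on row vectors as multiplication by $n$.

**Proposition 11.** *Let $X=RJ$ with $2\le J\le R$. Let $a$ live at scale $X$, be supported on primitive vectors, and satisfy $\|a\|_X\ll J^{-4}$. Let $\mathcal G$ be a $Y$-section, $N=XY$ and $u=a*\mathcal G$. Then*
$$\sum_{|n|^2\asymp R}\Big|\sum_{z:\ n\mid z}u(z)|z|^{it}\Big|\ll(1+|t|)^3N^{1+\varepsilon}\Big(\frac1{J^2}+\frac{R^2}{NJ}\Big)^{1/4},\tag{10}$$
*and, for $|\alpha|,|\beta|\le1$,*
$$\sum_m\sum_{|n|^2\asymp R}\alpha(m)\beta(n)u(mn)\ll N^{1+\varepsilon}\Big(\frac1{J^2}+\frac{R^3}{NJ}\Big)^{1/8}.\tag{11}$$

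*Proof.* Only primitive $n$ contribute. Put $L(n,g)=\mathbb Z^2ng^{-1}$, a lattice of index $|n|^2$ containing a primitive vector of $\mathbb Z^2$. We treat (10) as the case $\nu=1$ and (11) as the case $\nu=2$.

**Lattice sums.** For $\nu=1$, expand $|xg|^{it}$ by (T4). This only multiplies $a$ by linear phases, so we may take $t=0$. Attach to $(n,g)$ the lattice $\mathfrak L=L(n,g)$, and put $f(\mathfrak L)=\sum_{x\in\mathfrak L}a(x)$.

For $\nu=2$, apply Cauchy–Schwarz in $m$, which costs a factor $N/R$ in the square of (11). Attach to $(n,n',g,g')$ the lattice and the sum
$$\mathfrak L=\{(mng^{-1},mn'g'^{-1}):m\in\mathbb Z^2\},\qquad f(\mathfrak L)=\sum_{(x,x')\in\mathfrak L}a(x)\overline{a(x')}.$$
We keep only the tuples for which the cone of $g$, multiplied by $n'/n$, meets the cone of $g'$, since the others have $f=0$. Thus $(n,n',g)$ determines $g'$ up to $O(1)$ choices.

On $\mathfrak L$ we have $x'=x\mathbf M$ with $\mathbf M=g(n'/n)g'^{-1}$. Each entry of $\mathbf M$ is, up to sign, the determinant of two vectors of length $O(\sqrt Y)$ at an angle $O(1/Y)$. So $\mathbf M\ll1$.

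In both cases, let $r(\mathfrak L)$ be the number of tuples giving $\mathfrak L$. We must bound $\sum r(\mathfrak L)|f(\mathfrak L)|$, and we know that $\sum r(\mathfrak L)\ll R^\nu Y$.

**Coincidences.** We claim that
$$\sum r(\mathfrak L)^2\ll N^\varepsilon(R^\nu Y+Y^2).\tag{12}$$
Suppose $L(n,g)=L(\tilde n,\tilde g)$. Then $|n|^2=|\tilde n|^2$, and this number divides both forms $|xg|^2$ and $|x\tilde g|^2$ at a primitive $x$. So it divides their resultant. The forms are definite and have equal discriminant, so the resultant is nonzero unless $\tilde g^{-1}g$ is a unit of $\mathbb Z[i]$.

The pairs of tuples with $\tilde g^{-1}g$ a unit contribute $O(N^\varepsilon R^\nu Y)$ to (12). Each of the other $O(Y^2)$ pairs $(g,\tilde g)$ allows $O(N^\varepsilon)$ pairs $(n,\tilde n)$, by the divisor bound. This settles $\nu=1$.

For $\nu=2$, equality of the lattices gives one $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with
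$$\tilde n\tilde g^{-1}=\gamma ng^{-1},\qquad\tilde n'\tilde g'^{-1}=\gamma n'g'^{-1}.$$
The first equation determines $\gamma$. It is not a unit, since otherwise $\tilde g^{-1}g=\tilde n^{-1}\gamma n$ would be one. Transposing the second equation gives $L(\overline{\tilde n'},I)=L(\overline{n'},\gamma^{-T})$. The same resultant argument now leaves $O(N^\varepsilon)$ pairs $(n',\tilde n')$. There are then $O(1)$ pairs $(g',\tilde g')$, and (12) follows.

**The fourth moment.** We claim that, summing over distinct lattices,
$$\sum|f(\mathfrak L)|^4\ll N^\varepsilon R^{2\nu}J^2.\tag{13}$$
Let $P$ be a matrix whose rows form a reduced basis of $L(n,g)$. Their lengths are $\asymp\sqrt{R/s}$ and $\asymp\sqrt{Rs}$, for one of $O(\log N)$ dyadic values $1\le s\ll R$. Fix $s$. Then $P$ lies in a box $\mathcal B$ of $O(R^2)$ integer matrices. For $\nu=2$, so does $P'=P\mathbf M$. We have
$$f(\mathfrak L)=\sum_ya(yP)\qquad\text{or}\qquad f(\mathfrak L)=\sum_ya(yP)\overline{a(yP')},$$
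where $y$ runs over the primitive vectors with $|y_1|\ll\sqrt{Js}$ and $|y_2|\ll\sqrt{J/s}$. If $s/J$ is large, then $y=\pm(1,0)$ and the bound is trivial. Otherwise there are $O(J)$ vectors $y$.

Extend the sum to all $P$ (and $P'$) in $\mathcal B$, and expand. The result is at most
$$\sum_{y^1,\dots,y^4}\Big|\sum_{P\in\mathcal B}a(y^1P)a(y^2P)\overline{a(y^3P)a(y^4P)}\Big|^\nu.$$
There are $O(J^2)$ quadruples in which every vector equals another up to sign. They contribute $O(R^{2\nu}J^2)$.

In any other quadruple, one vector, say $y^1$, is parallel to none of the others. Choose a prime $p$ that is a large constant times $\sqrt X$. Since $P,yP\ll\sqrt X$ and $\det(y^i,y^j)\ll J$, we may work modulo $p$.

The indicator of $\mathcal B$ is a combination of characters of total mass $O(\log^4p)$. Each character of $P$ is a character of $y^1P$ times a character of $y^2P$. For $j=2,3,4$ we can translate $P$ so as to fix $y^jP$ and move $y^1P$ arbitrarily. Three applications of Cauchy–Schwarz (the generalized von Neumann inequality) therefore bound the inner sum by
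$$O\big(p^4\log^4p\cdot\|a\|_X\big)\ll N^\varepsilon R^2J^{-2}.$$
Summing over $O(J^4)$ quadruples proves (13).

**Conclusion.** By Hölder's inequality and $N=RJY$,
$$\sum r|f|\le\Big(\sum|f|^4\Big)^{1/4}\Big(\sum r^2\Big)^{1/4}\Big(\sum r\Big)^{1/2}\ll R^{\nu-1}N^{1+\varepsilon}\Big(\frac1{J^2}+\frac{R^{\nu+1}}{NJ}\Big)^{1/4}.$$
This gives (10) and (11). ∎

## 8. Comparison with a single model

Let $w=1_{\mathcal O}V(|z|^2/N)$ be a piece at scale $N$. Put $K=N^{c_1}$, where $c_1\le1/100$ is small enough for Proposition 6. Define
$$\rho^\sharp=S_Kw,\qquad w^\flat=w-\varpi\rho^\sharp.$$

**Proposition 12.** *There are absolute $\eta,c>0$ such that the following hold for $|\alpha|,|\beta|\le1$, with $\beta$ supported on $|n|^2\asymp R$.*

**(I)** *If $R\le N^{1/2+\eta}$, then $\sum_{m,n}\beta(n)w^\flat(mn)|mn|^{it}\ll(1+|t|)^3N^{1-c}$.*

**(II)** *If $N^\eta\le R\le N^{1/3+\eta}$, then $\sum_{m,n}\alpha(m)\beta(n)w^\flat(mn)\ll N^{1-c}$.*

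*Proof.* Choose a small absolute $\kappa>0$, and then $\eta$ much smaller. The condition $n\mid z$ is an average of linear phases. So, by Proposition 6 and (T4), the sum in (I) is $O((1+|t|)^3RNK^{-c})$. This settles $R<N^\eta$.

Now let $N^\eta\le R\le N^{1/2+\eta}$. Put $J=R^\kappa$, and choose $Y=J^i$ so that $X=N/Y\in[RJ,RJ^2)$. Note that $i\le1/(\kappa\eta)$ and $Y\ge N^{1/3}$. Cutting $i$ times gives
$$w=V(|z|^2/N)\sum a*\mathcal G_1*\dots*\mathcal G_i.$$
There are $O(1)$ terms, each $a$ is a piece at scale $X$, and the $\mathcal G_l$ are $J$-sections.

By Proposition 10, each $a$ has a $Q$-smooth model $\rho$ with $\|a-\varpi\rho\|_X\ll J^{-16}$, where $Q=J^C\le R^{1/1000}$. Put
$$\rho_*=V(|z|^2/N)\sum\rho*\mathcal G_1*\dots*\mathcal G_i.$$
Remove $V$ by Mellin inversion, and apply Proposition 11 with $X/R$ in place of $J$. This proves (I) and (II) with $w-\varpi\rho_*$ in place of $w^\flat$. Indeed, $J\ge N^{\kappa\eta}$ always, and $J\ge N^{\kappa/4}\ge N^{4\eta}$ when $R\ge N^{1/4}$.

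It remains to prove, for arbitrary $|\alpha|,|\beta|\le1$, that
$$\sum_{m,n}\alpha(m)\beta(n)\varpi(mn)(\rho_*-\rho^\sharp)(mn)\ll N^{1-c}.\tag{14}$$

**Mellin coefficients.** Put $\tilde\rho(k,t)=N^{-1}\int\rho\,\psi_{k,t}$ and $\tilde w(k,t)=N^{-1}\sum w\,\psi_{k,t}$. Write $F=\tilde\rho_*-\tilde\rho^\sharp$ and $\mathfrak c=|k|+|t|$. By Parseval, $\sum_k\int|F|^2dt\ll1$.

Integration by parts shows that $\tilde\rho_*$ is negligible unless $|k|\le YQ^2$ and $|t|\le Q^2$. Likewise $\tilde\rho^\sharp=\tilde w\int\phi_K\psi_{k,t}$ is negligible unless $\mathfrak c\le K^2$. Here negligible means $O_B((N\mathfrak c)^{-B})$ for every $B$. We claim that
$$F\ll1/J\quad(\mathfrak c\le J^4),\qquad F\ll\mathfrak c^{-1/16}\quad(\mathfrak c\ge J^4).\tag{15}$$

Let $\mathfrak c\le J^4$. Then $\tilde\rho^\sharp-\tilde w\ll J^4/K\ll1/J$. For each $g$, the function $V(|xg|^2/N)\psi_{k,t}(xg)$ agrees with a $J^4$-smooth function on the supports of $a$ and $\rho$. So (T4) and (T5) give
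$$\tilde w-\tilde\rho_*\ll J^{12}J^{-16}+QJ^4X^{-1/4}\ll1/J.$$

Let $\mathfrak c\ge J^4$, within the ranges above. Choose $Y'=J^l$ with $\mathfrak c^{1/4}\le Y'\le\mathfrak c^{1/2}$. Then $l\le i$. Each term of $\rho_*$ or $w$ has the form $V\cdot(\sigma*\mathcal G')$, where $\mathcal G'$ is a $Y'$-section and $\sigma$ lives at scale $N/Y'$. Put
$$\Psi(x)=\sum_{g\in\mathcal G'}V(|xg|^2/N)\psi_{k,t}(xg).$$
Write $x=r(\theta,1)$ and apply Lemma 4 for each $r$, with $H\ge\mathfrak c^{1/2}$. This gives $\int|\Psi|\ll N\mathfrak c^{-1/16}$ over the region $x_1,x_2\asymp\sqrt{N/Y'}$, which bounds $\tilde\rho_*$. For $\tilde w$ we need only $\mathfrak c\le K^2$. There, replacing $\sum|\Psi|$ by $\int|\Psi|$ costs $O(\mathfrak c\sqrt{NY'})$, which is acceptable. This proves (15).

**A mean value.** Let $K_1\ge K_2\ge1$ and $M\le N^C$. For coefficients $\alpha(m)\ll N^\varepsilon$,
$$\sum_{|k|\le K_1}\int_{|t|\le K_2}\Big|\sum_{|m|^2\asymp M}\frac{\alpha(m)\overline{\psi_{k,t}(m)}}{|m|^2}\Big|^2dt\ll N^{\varepsilon}\Big(1+\frac{K_1K_2}M\Big).\tag{16}$$
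To see this, insert Fejér majorants. The left side is at most $N^\varepsilon K_1K_2M^{-2}$ times the number of pairs $(m,m+h)$ with $|h|\ll\sqrt M/K_2$ and $\det(m,h)\ll M/K_1$. For $h=dh_0$ with $h_0$ primitive, there are $\ll(1+M/(dK_1))\sqrt M/|h_0|$ choices of $m$. Including $h=0$, the total is $\ll M\log N+M^2/(K_1K_2)$, which gives (16).

**Proof of (14).** First omit $\varpi$. Exchange the names of the variables if necessary, so that $m$ is the longer one. Then $|m|^2\asymp M$ with $M\ge\max(\sqrt N,Y)$, and $|n|^2\asymp R'$ with $R'\ge\sqrt R$. Put $j=\lceil\log N/\log R'\rceil$. Then $j$ is absolutely bounded and $N^{1/j}\ge R^{1/4}$.

Let $\mathcal A(k,t)$ and $\mathcal B(k,t)$ be the inner sums in (16) formed from $\alpha$ and $\beta$. By Mellin inversion, our sum is
$$\ll N\sum_k\int|F\mathcal A\mathcal B|\,dt.$$
On any region of $(k,t)$, Hölder's inequality bounds $\sum\int|F\mathcal{AB}|$ by
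$$\|F\|_\infty^{1/j}\,\|F\|_2^{1-1/j}\,\|\mathcal A\|_2\,\|\mathcal B^j\|_2^{1/j}.$$
Only two regions are not negligible. We use (15) and (16) on each.

* On $|k|,|t|\le N^{1/4}$, the bound is $O(N^\varepsilon J^{-1/(4j)})$.
* On $N^{1/4}<|k|\le YQ^2$, $|t|\le Q^2$, it is $O(N^\varepsilon Q^2N^{-1/(64j)})\ll N^\varepsilon Q^2R^{-1/256}\ll N^\varepsilon/J$.

To restore $\varpi$, use (T5) with $\Delta=J^{1/(40j)}$. For each $d\le\Delta$, split $m$ and $n$ into classes modulo $dq_0$. This produces $O(\Delta^5)$ sums of the kind just treated, and an error $O(N^{1+\varepsilon}/\Delta)$. Since $J\ge N^{\kappa\eta}$, (14) follows. ∎

## 9. Proof of Theorem 3

For primitive $z$, $\Lambda(|z|^2)$ equals the von Mangoldt function of the ideal $(z)$ of $\mathbb Z[i]$. We use Heath-Brown's identity [HB] on ideals:
$$\Lambda=\sum_{j=1}^3(-1)^{j-1}\binom3j\,\mu_U^{*j}*1^{*(j-1)}*\log .$$
Here $*$ is Dirichlet convolution, $\mu_U$ is the Möbius function restricted to norms at most $U$, and the identity holds for norms at most $U^3$. Take $U\asymp N^{1/3}$.

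Insert smooth dyadic partitions. We get $O(\log^6N)$ convolutions of at most six variables, whose norms have sizes $N_l$ with product $\asymp N$.

If some subproduct of the $N_l$ lies in $[N^\eta,N^{1/3+\eta}]$, apply (II). Otherwise, the $N_l$ below $N^\eta$ have product below $N^\eta$. The remaining $N_l$ exceed $N^{1/3+\eta}$, so there are at most two of them, and they carry smooth coefficients. The larger is $\gg N^{(1-\eta)/2}$. After Mellin inversion of its weight, (I) applies. Therefore
$$\sum_zw^\flat(z)\Lambda(|z|^2)|z|^{it}\ll(1+|t|)^3N^{1-c}.$$
Smooth the cutoff $|z|^2\le N_0$ at relative scale $N^{-c'}$, with $c'$ small and absolute, and apply Mellin inversion. We obtain, uniformly in $N_0$,
$$\sum_{|z|^2\le N_0}w^\flat(z)\Lambda(|z|^2)\ll N^{1-c}.\tag{17}$$

For the model, the definition of $S_K$ gives
$$\sum_{|z|^2\le N_0}\varpi(z)\rho^\sharp(z)\Lambda(|z|^2)=\sum_{|x|^2\le N_0}w(x)\sum_z\varpi(z)\Lambda(|z|^2)\frac{\phi_K(z/x)}{|x|^2}+O\Big(\frac{N\log N}K\Big).\tag{18}$$
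If the class $b$ of $\mathcal O$ is not invertible in $\mathbb Z[i]/q_0$, only powers of primes dividing $q_0$ occur. The left side is then $O(\log N)$.

Suppose $b$ is invertible, and let $\Phi=\#(\mathbb Z[i]/q_0)^\times$. We use Coleman's prime number theorem for a fixed ray class [Co]. Take any region $N\le|z|^2<N+h$, $\theta_1\le\arg z\le\theta_2$, with $N^{4/5}\le h\le N$ and $\theta_2-\theta_1\ge N^{-1/5}$. The sum of $\log|z|^2$ over the Gaussian primes $z\equiv b\bmod q_0$ in this region is asymptotic to $4/(\pi\Phi)$ times its area.

Since $K\le N^{1/100}$, we can approximate $\phi_K(z/x)$ by step functions on such regions. So the inner sum in (18) is, uniformly in $x$,
$$\frac4{\pi\Phi}\,q_0^2\prod_{p\nmid q_0}(1-p^{-2})^{-1}+o(1)=\mathfrak S+o(1).$$
The last equality uses $\Phi=q_0\varphi(q_0)\prod_{p\mid q_0}(1-\chi_4(p)/p)$ and $4/\pi=\prod_p(1-\chi_4(p)/p)$.

Add (17) and (18). Then sum over a nonnegative smooth dyadic partition of unity and over the classes $b$. This proves Theorem 3. ∎
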